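\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand\pd{\partial}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\ep{\epsilon}
\newcommand\h{\mathcal H}
\newcommand\cl{\mathcal L}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cN{\mathcal N}
\newcommand\cT{\mathcal T}

\begin{document}

\title[Sharp growth for the linearized Prandtl equations]
{Sharp growth for the linearized Prandtl equations around a shear flow with general decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35, 76D10, 35B50, 35R25}
\keywords{Prandtl equations, ill-posedness, shear flow, optimal growth rate, tunnelling}

\begin{abstract}
Liu and Yang proved that the Prandtl equations are linearly ill-posed around a shear flow with general decay and a non-degenerate critical point. We find the optimal exponential rate in their theorem, allow any loss of derivatives, and replace their hypothesis by the necessary and sufficient one, that the profile is not monotone. When one critical point dominates, we obtain the high frequency asymptotics of the norm of the solution operator, including the constant. For piecewise monotone profiles we bound the growth exponent on any time interval by a variational formula, which is exact when the optimal path is regular. This path may tunnel from one critical point to another.
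\end{abstract}

\maketitle

\section{Introduction and main results}

Prandtl's equations govern the thin layer in which a slightly viscous fluid adjusts to the no-slip condition at a wall. They are locally well-posed when the tangential velocity is strictly monotone in the normal variable, by the work of Oleinik \cite{OS} and its Sobolev versions \cite{AWXY,MW}. G\'erard-Varet and Dormy \cite{GD} discovered that a non-degenerate critical point of a shear flow amplifies the tangential frequency $k$ at a rate of order $\sqrt k$. Liu and Yang \cite{LY} freed this result from the assumption of exponential decay. The purpose of this paper is to determine which shear flows are unstable, and how fast the perturbations grow.

Let $u_s(t,y)$ solve
\begin{equation}\label{heat}
\pd_tu_s=\pd_y^2u_s,\qquad u_s|_{y=0}=0,\qquad \lim_{y\to+\infty}u_s=U_0,\qquad u_s|_{t=0}=U_s.
\end{equation}
As in \cite{LY}, we assume throughout that
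\[
u_s-U_0\in C^0\big([0,\infty);W^{4,\infty}(\R^+)\big)\cap C^1\big([0,\infty);W^{2,\infty}(\R^+)\big),
\]
and we impose no rate of decay. The linearized Prandtl equations on $\T\times\R^+$ are
\begin{equation}\label{lin}
\begin{cases}
\pd_tu+u_s\pd_xu+v\pd_yu_s-\pd_y^2u=0,\qquad \pd_xu+\pd_yv=0,\\
(u,v)|_{y=0}=0,\qquad \lim_{y\to+\infty}u=0.
\end{cases}
\end{equation}
For $u=e^{ikx}w(t,y)$ they become
\begin{equation}\label{mode}
\pd_tw+iku_sw-\pd_y^2w=ik\,\pd_yu_s\int_0^yw,\qquad w|_{y=0}=0.
\end{equation}
This problem has a unique mild solution in the class $|w|\le Ce^y$, on which the integral term is a bounded operator. Let $T(t,s)$ and $T_k(t,s)$ be the solution operators of \eqref{lin} and \eqref{mode}. We use the norms
\[
\|w\|_\alpha=\|e^{\alpha y}w\|_{L^\infty},\qquad
\Big\|\sum_ke^{ikx}w_k\Big\|_{\h^m_\alpha}^2=\sum_k(1+k^2)^m\|w_k\|_\alpha^2 .
\]
Fix $\alpha,\delta>0$ and $m\in\R$. Write $\|T_k\|=\sup\{\|T_kw\|_0:\|w\|_\alpha\le1\}$ and
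\[
\cN(\sigma,\mu)=\sup_{0\le s<t\le\delta}\big\|e^{-\sigma(t-s)\sqrt{|\pd_x|}}\,T(t,s)\big\|_{\cl(\h^m_\alpha,\h_0^{m-\mu})}.
\]
All lower bounds below pass to $\alpha=0$ by inclusion.

The theorem of \cite{LY} says that if $U_s$ has a non-degenerate critical point, then $\cN(\sigma,\mu)=\infty$ for some $\sigma>0$ and all $\mu<\frac12$. Arbitrary $\mu$ was reached in \cite{GD} for particular flows. De Anna and Kortum \cite{DK2} pointed out that such statements, which involve a supremum over $s$, do not imply ill-posedness of the problem starting at $s=0$. For exponentially decaying profiles that are exactly quadratic near a critical point, they proved growth from $s=0$ up to times of order $k^{-1/4}$, and deduced non-existence in the Gevrey class $4$. In the other direction, the Gevrey $2$ theory of Dietert and G\'erard-Varet \cite{DG} gives upper bounds $e^{C\sqrt k(t-s)}$, with a constant that does not match the instability.

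We count $y=\infty$ as a critical point, with $u_s(t,\infty)=U_0$ and $\pd_y^2u_s(t,\infty)=0$. Let $\cC(t)\subset[0,\infty]$ be the set of critical points of $u_s(t,\cdot)$, and put
\[
\gamma(t,y)=\tfrac12|\pd_y^2u_s(t,y)|^{1/2},\qquad
\Gamma(t)=\max_{y\in\cC(t)}\gamma(t,y),\qquad \sigma_\delta=\max_{[0,\delta]}\Gamma .
\]
Our first result makes no assumption on the number or the order of the critical points.

\begin{theorem}\label{thm1}
\begin{itemize}
\item[(i)] If $0\le\sigma<\sigma_\delta$, then $\cN(\sigma,\mu)=\infty$ for every $\mu\in\R$.
\item[(ii)] If $\sigma\ge\sigma_\delta$ and $\sigma>0$, then $\cN(\sigma,\frac12)<\infty$.
\item[(iii)] $\sigma_\delta>0$ if and only if $U_s$ is not monotone. If $U_s$ is monotone, then
\[
\|T_k(t,s)w_0\|_{L^\infty}\le\|w_0\|_{L^\infty}+|k|(t-s)\|U_s'\|_{L^\infty}\|w_0\|_{L^1},
\]
so that $\cN(0,1)<\infty$.
\item[(iv)] If $\Gamma(t)>0$, then $\liminf_{k\to\infty}k^{-1/2}\log\|T_k(t,s)\|>0$ for each $s\in[0,t)$.
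\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
If $U_s$ is not monotone, there is an initial datum, exponentially decaying in $y$ and belonging to every Gevrey class of index greater than $2$ in $x$, for which \eqref{lin} has no solution in $L^\infty(0,\delta;\h_0^m)$ for any $\delta>0$ and $m\in\R$.
\end{corollary}

If one critical point dominates, the norm can be computed. The time interval need not be short.

\begin{theorem}\label{thm2}
Let $0\le s<t$, and let $a:[s,t]\to(0,\infty)$ be a continuous curve of critical points such that $\gamma(r,a(r))>\gamma(r,y)$ for all other $y\in\cC(r)$. Then, as $k\to+\infty$,
\[
\|T_k(t,s)\|=(K+o(1))\,k^{1/4}\exp\Big(\sqrt k\int_s^t\Gamma(r)\,dr\Big),
\]
where
\[
K=\sqrt{\frac\pi8}\;\frac{e^{-\alpha a(s)}\sup_{y>a(t)}|\pd_yu_s(t,y)|}{\Gamma(s)^{9/8}\,\Gamma(t)^{3/8}}\,
\exp\Big(-\frac5{72}\int_s^t\dot a^2\,dr\Big).
\]
\end{theorem}

In general, critical points overtake one another and merge. One might expect the growth exponent to be $\int_s^t\Gamma$, or else the largest integral of $\gamma$ along a curve of critical points. Both guesses are false, as we show in Section \ref{sec4}.

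Call $u_s(r,y)$ the \emph{level} of a critical point $y\in\cC(r)$. An \emph{itinerary} on $(s,t)$ is a right-continuous path $a(r)\in\cC(r)$, with left limits on $(s,t]$ and finitely many jumps, whose level $c(r)=u_s(r,a(r))$ is continuous. Define
\begin{gather*}
d_{r,c}(y,y')=\Big|\int_y^{y'}\sqrt{\tfrac12|u_s(r,z)-c|}\,dz\Big|,\\
\cA(a)=\int_s^t\gamma(r,a(r))\,dr-\sum_{\rm jumps}d_{r,c(r)}\big(a(r-),a(r)\big),\qquad
\Lambda(s,t)=\sup_a\cA(a).
\end{gather*}
We call $\cA(a)$ the action. An itinerary $a$ is \emph{regular} if the following hold.
\begin{itemize}
\item[(R1)] All the critical points $a(r)$ and $a(r-)$ are non-degenerate.
\item[(R2)] At each jump, $\pd_y^2u_s$ has different values at the two ends, and no critical point of the same level lies strictly between them.
\item[(R3)] For some $\ep_0>0$, every other itinerary has action at most $\cA(a)-\ep_0$.
\end{itemize}
When there are finitely many itineraries, (R3) just says that $a$ is the unique maximizer.

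\begin{theorem}\label{thm3}
Suppose that $U_s\not\equiv0$ and that $U_s'$ changes sign finitely many times. Then, for all $0\le s<t$,
\[
\limsup_{k\to\infty}k^{-1/2}\log\|T_k(t,s)\|\le\Lambda(s,t).
\]
If there is a regular itinerary, the limit exists and equals $\Lambda(s,t)$.
\end{theorem}

In the regular case, $\Lambda(s,t)$ is therefore the exact loss of Gevrey $2$ radius between the times $s$ and $t$. We do not prove equality without the regularity assumption.

Let us mention some related work and the origin of our tools. Further ill-posedness results are in \cite{GN,GuoN,LWY,DKS}, and well-posedness results without strict monotonicity are in \cite{CWZ,LMY,ZW}. Our auxiliary unknowns are those of \cite{DG,LMY}. The local growing mode is that of \cite{GD}. Its explicit form and its relation to the harmonic oscillator were found in \cite{DK1}. The proof of Theorem \ref{thm3} borrows the Agmon distance and the flux computation from the theory of multiple wells \cite{HS} (see \cite{AFHR} for stationary complex potentials), analytic symbols from \cite{Sj}, and relaxed upper limits from \cite{BP}.

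Section \ref{sec2} proves Theorems \ref{thm1} and \ref{thm2}, and Section \ref{sec3} proves Theorem \ref{thm3}. The last section contains an example of tunnelling and a remark on three dimensions.

\section{Linear instability}\label{sec2}

From now on $u$ stands for the shear flow $u_s$, and times range over a bounded interval. By conjugation it suffices to take $k\ge1$, and we set $h=k^{-1/2}$. The positive constants $C$ and $\ep$ do not depend on $h$.

The odd extension of $u$ solves the heat equation on the line. Hence $u$ is holomorphic for $\Re t>0$ and $y\in\mathbb C$, and $\|\pd_y^{4+j}u\|_0\le Ct^{-j/2}$. By interpolation, $u,u_y,u_{yy}$ are continuous on $[0,\infty)\times[0,\infty]$, and $u_{yy}$ vanishes at $y=0$ and $y=\infty$. Since the critical set is closed and non-degenerate critical points persist, $\Gamma$ is continuous.

\subsection{Instability mechanism}

Set
\[
P=\pd_t+iku-\pd_y^2,\qquad B(b)=\begin{pmatrix}0&1\\2ib&0\end{pmatrix},\qquad L=P-h^{-1}B(u_{yy}),
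\]
and let $G(t,s)$ be the solution operator of the local system
\begin{equation}\label{sys}
LZ=0,\qquad \pd_yZ_1=Z_2=0\quad\text{at }y=0.
\end{equation}
Given a solution, put $\Phi=h\int_0^yZ_1$ and $w=JZ:=Z_2+iku_y\Phi$. Then $\pd_yP\Phi=w$, and $P\Phi=0$ at the wall. As $u_y$ solves the heat equation,
\[
Pw=2iku_{yy}\Phi_y+ik(u_yP\Phi-2u_{yy}\Phi_y)=iku_y\int_0^yw.
\]
Therefore
\begin{equation}\label{TG}
T_k(t,s)w_0=JG(t,s)(0,w_0),\qquad \|JZ\|_0\le Ch^{-1}\|Z\|_\alpha .
\end{equation}
Because $u$ is real, the Dirichlet and Neumann propagators of $P$ are pointwise dominated by the Neumann heat kernel. In particular,
\begin{equation}\label{crude}
\|G(t,s)f\|_{\alpha'}\le Ce^{(C/h+\alpha'^2)(t-s)}\|f\|_{\alpha'},\qquad \alpha'\ge0 .
\end{equation}

Near a critical point with $u_{yy}=b\ne0$, on the scales $h$ in $t$ and $h^{1/2}$ in $y$, the system is modelled by
\begin{equation}\label{model}
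f_\theta+\omega^2z^2f-f_{zz}=B(b)f,\qquad \omega=\sqrt{ib/2},\quad \gamma=\Re\omega=\tfrac12|b|^{1/2}.
\end{equation}
By Mehler's formula, its semigroup $\cE_\theta$ has the kernel
\[
e^{\theta B(b)}\Big(\frac{\omega}{2\pi\sinh2\omega\theta}\Big)^{1/2}
\exp\Big(-\frac\omega4\big[(z+z')^2\tanh\omega\theta+(z-z')^2\coth\omega\theta\big]\Big).
\]
The eigenvalues of $B(b)$ are $\pm2\omega$. So, once $\gamma\theta$ exceeds an absolute constant, we have for $\|f\|_{L^\infty}\le1$
\begin{equation}\label{mehler}
|\cE_\theta f(z)|\le Ce^{\gamma\theta-\gamma z^2/4},\qquad
\cE_\theta f=\ell(f)\,e^{\omega\theta-\omega z^2/2}(1,2\omega)+O(e^{-\gamma\theta}),
\end{equation}
locally uniformly in $b\neq0$. Here
\[
\ell(f)=\frac1{4\sqrt{\pi\omega}}\int_\R(2\omega f_1+f_2)e^{-\omega z^2/2}dz,\qquad \ell(\cE_\theta f)=e^{\omega\theta}\ell(f).
\]

Let $I$ be a compact time interval, and let $a_1,\dots,a_n$, $n\ge0$, be disjoint curves of non-degenerate critical points on $I$. Let $\lambda>0$ be continuous on $I$, and suppose that
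\begin{equation}\label{dom}
\gamma\le\lambda\ \text{ on these curves},\qquad \gamma<\lambda\ \text{ at all other critical points}.
\end{equation}
Write $\ell_j(t)f=\ell\big(f(a_j(t)+h^{1/2}\cdot)\big)$, where $b=u_{yy}(t,a_j(t))$ and $f$ is extended by zero.

\begin{lemma}\label{step}
There is $M\ge1$ with the following property. If $h$ is small, $t,t+Mh\in I$, $\|f\|_\alpha\le1$ and $\ell_j(t)f=0$ for all $j$, then
\[
\|G(t+Mh,t)f\|_\alpha\le\tfrac14e^{M\lambda(t)},\qquad \ell_j(t+Mh)G(t+Mh,t)f=o(1),
\]
uniformly in $t$ and $f$ as $h\to0$.
\end{lemma}

\begin{proof}
Let $\lambda_0=\min\lambda$. The critical points off the curves with $\gamma\ge\lambda_0/4$ form a compact set, on which $\gamma\le\lambda-\eta$ for some $\eta>0$. Take sequences $h\to0$, $(t_h,y_h)\to(t_0,y_0)\in I\times[0,\infty]$ and data $f_h$ as in the statement. The function
\[
Y(\theta,z)=e^{\alpha y_h}\big(G(t_h+h\theta,t_h)f_h\big)(y_h+h^{1/2}z)
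\]
solves $Y_\theta+ih^{-1}uY-Y_{zz}=B(u_{yy})Y$, with $|Y(0,z)|\le e^{-\alpha h^{1/2}z}$. By Duhamel's formula and heat kernel domination, a change of size $o(1)(1+|z|)^3$ in the real coefficients $h^{-1}u$ and $u_{yy}$ changes $Y(M,\cdot)$ by $o(1)$, locally uniformly. So does the removal of the factor $e^{-\alpha h^{1/2}z}$ from the data. Put $b=u_{yy}(t_0,y_0)$.

If $\gamma(t_0,y_0)\le\lambda_0/4$, we replace $B(u_{yy})$ by $B(b)$. Domination gives
\[
|Y(M,0)|\le C(1+M)e^{M\sqrt{2|b|}}+o(1),\qquad \sqrt{2|b|}\le\tfrac34\lambda_0 .
\]
Otherwise $0<y_0<\infty$. With $b_h=u_{yy}(t_h,y_h)$ and $z_h=h^{-1/2}u_y(t_h,y_h)/b_h$,
\[
h^{-1}u={\rm const}+b_h\theta+\tfrac12b_h(z+z_h)^2+O\big(h^{1/2}(1+|z|)^3\big).
\]
Thus $Y(M,\cdot)$ is given, up to a phase and $o(1)$, by $\cE_M$ in the variable $z+z_h$, and we apply \eqref{mehler}. If $|z_h|\to\infty$, then $Y(M,0)\to0$. If $z_h$ is bounded, then $y_0$ is critical. When it is off the curves, $|Y(M,0)|\le Ce^{M(\lambda(t_0)-\eta)}+o(1)$. When it is on $a_j$, we have $y_h-h^{1/2}z_h=a_j(t_h)+O(h)$. The projection $\ell$ of the data is then $o(1)$, and $|Y(M,0)|\le C+o(1)$.

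The constants $C$ depend neither on $M$ nor on the sequences, so the first claim holds for $M$ large. For the second, take $y_h=a_j(t_h)$ and use $\ell\circ\cE_M=e^{\omega M}\ell$ and dominated convergence.
\end{proof}

\subsection{Construction of approximate solutions}\label{approx}

Let $a(t)$ be a curve of non-degenerate critical points with level $c(t)$, and let $b(t),\omega(t),\gamma(t)$ be as in \eqref{model}. Since the tangential variable no longer appears, we write $x=y-a(t)$. Define
\[
p=\sqrt{i(u-c)}=\omega x+O(x^2),\qquad S=\int_{a(t)}^yp,\qquad \Theta=\int_s^t(-ikc+h^{-1}\omega).
\]
Then
\begin{equation}\label{wkb}
\begin{gathered}
hL(e^{\Theta-S/h}\zeta)=e^{\Theta-S/h}\big(\cT+h(\pd_t-\pd_y^2)\big)\zeta,\\
\cT=2p\pd_y+p_y+\omega-S_t-B(u_{yy}).
\end{gathered}
\end{equation}
A formal solution $\zeta=\sum h^n\zeta_n$ must satisfy
\begin{equation}\label{transport}
\cT\zeta_0=0,\qquad \cT\zeta_{n+1}=-(\pd_t-\pd_y^2)\zeta_n .
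\end{equation}
Since $(p^2)_{yy}=iu_{yy}$, the first equation is solved by
\[
\zeta_0=\beta(t)e^{\Psi}(1,2p_y),\qquad \Psi=\int_{a(t)}^y\frac{p_y-\omega+S_t}{2p}.
\]
To leading order, $\cT$ acts on the coefficient of $x^j$ as $2\omega(j+1)-B(b)$. This matrix is invertible for $j\ge1$. For $j=0$ its range is annihilated by $(2\omega,1)$. The solvability condition for $\zeta_{n+1}$ is therefore
\begin{equation}\label{solv}
(2\omega,1)\cdot(\pd_t-\pd_y^2)\zeta_n\big|_{x=0}=0.
\end{equation}
Let $\nu=\dot\omega/\omega$. Differentiating $u_y(t,a)=0$ and $b=u_{yy}(t,a)$ gives $\pd_y^3u=-b\dot a$ and $\pd_y^4u=b(2\nu+\dot a^2)$ on the curve. Hence
\begin{align*}
p&=\omega x\Big(1-\frac{\dot a}6x+\Big(\frac\nu{12}+\frac{\dot a^2}{36}\Big)x^2+\cdots\Big),\\
\Psi&=-\frac{2\dot a}3x+\Big(\frac{3\nu}{16}+\frac{\dot a^2}{144}\Big)x^2+\cdots,
\end{align*}
and \eqref{solv} with $n=0$ reads $\dot\beta=(\frac18\nu-\frac5{72}\dot a^2)\beta$. We take
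\begin{equation}\label{beta}
\beta(t)=\Big(\frac{\gamma(t)}{\gamma(s)}\Big)^{1/8}\exp\Big(-\frac5{72}\int_s^t\dot a^2\Big).
\end{equation}

In this section a few terms suffice. Let $Q$ be $e^{\Theta-S/h}(\zeta_0+h\zeta_1)$, with $S,\zeta_0,\zeta_1$ replaced by their Taylor polynomials in $x$ of degrees $4,2,0$, and cut off to a small fixed neighbourhood of $x=0$. We choose $\zeta_1|_{x=0}$ to be annihilated by $(2\omega,1)$. The coefficients then involve only $\beta$ and $\pd_y^ju(t,a)$ for $j\le4$. Where the cut-off equals one, \eqref{wkb} and \eqref{transport} bound $e^{-\Theta+S/h}LQ$ by
\[
Ct^{-1/2}\big(h^{-2}|x|^5+h^{-1}|x|^3+|x|\big)+Ct^{-1}\big(h^{-1}x^4+x^2+h\big).
\]
As $\Re S\ge\ep x^2$, it follows that
\begin{equation}\label{res}
\|LQ\|_\alpha\le C(h/t)^{1/2}|e^\Theta|\qquad\text{for }t\ge h.
\end{equation}
For all $t\ge0$, $Q$ differs by $O(h^{1/2}|e^\Theta|)$ from the cut-off Gaussian $\beta e^{\Theta-\omega x^2/2h}(1,2\omega)$, whose image under $L$ is $O(h^{-1/2}|e^\Theta|)$. Integrating in $y$, we also find, in $L^\infty$,
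\begin{equation}\label{JQ}
JQ=k^{1/4}\beta e^\Theta\big(i\sqrt{2\pi/\omega}\;u_y1_{y>a(t)}+o(1)\big).
\end{equation}

\begin{prop}\label{asym}
Assume \eqref{dom}. Let $Q_j,\Theta_j,\beta_j$ be associated with $a_j$, and put $E(t)=\exp(h^{-1}\int_s^t\lambda)$. For $\|f\|_\alpha\le1$ we have $\|G(t,s)f\|_\alpha\le CE(t)$, uniformly for $s\le t$ in $I$. For fixed $s<t$, uniformly in $f$,
\[
G(t,s)f=\sum_j\xi_jQ_j(t)+O\big(h^{3/2}E(t)\big),\qquad \big(\xi_j-\ell_j(s)f\big)e^{\Theta_j(t)}=o(E(t)).
\]
\end{prop}

\begin{proof}
Let $t_l=s+lMh$. By Duhamel's formula,
\[
G(t_{l+1},t_l)Q_j(t_l)=Q_j(t_{l+1})+O\big(\ep_l|e^{\Theta_j(t_l)}|\big).
\]
Here $\ep_l=h^{3/2}t_l^{-1/2}$ for $l\ge1$ by \eqref{res}, and the Gaussian approximation gives $\ep_l=h^{1/2}$ for $l=0$. Thus $\sum\ep_l=O(h^{1/2})$.

Since $\ell_iQ_j=(\delta_{ij}+o(1))\beta_je^{\Theta_j}$, we can write $G(t_l,s)f=\sum_j\xi_{j,l}Q_j(t_l)+R_l$ with $\ell_j(t_l)R_l=0$ for all $j$. Put $r_l=\|R_l\|_\alpha/E(t_l)$ and
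\[
X_l=\sum_j\frac{|\xi_{j,l}e^{\Theta_j(t_l)}|}{E(t_l)},\qquad
\Delta_l=\sum_j\frac{|(\xi_{j,l+1}-\xi_{j,l})e^{\Theta_j(t_{l+1})}|}{E(t_{l+1})}.
\]
The ratios $|e^{\Theta_j}|/E$ are non-increasing, so Lemma \ref{step} gives
\[
\Delta_l\le C\ep_lX_l+o(1)r_l,\qquad r_{l+1}\le\tfrac12r_l+C\ep_lX_l,\qquad X_{l+1}\le X_l+\Delta_l .
\]
Hence $X_{l+1}+r_{l+1}\le(1+C\ep_l)(X_l+r_l)$, and $X_l+r_l\le C$. It follows that $\sum r_l\le C$ and $\sum\Delta_l=o(1)$, and that $r_l=O(h^{3/2})$ when $t_l-s$ is bounded below. Also $\xi_{j,0}=\ell_j(s)f+o(1)$. The last, incomplete step is covered by \eqref{crude} and \eqref{res}. Bounded values of $k$ are covered by \eqref{crude}.
\end{proof}

\subsection{A maximum principle for the adjoint problem}

Proposition \ref{asym} gives lower bounds only while a non-degenerate critical point dominates. To reach earlier times we use the transposed system. With $P^T=-\pd_t+iku-\pd_y^2$, it reads
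\begin{equation}\label{adj}
P^T\psi=2ih^{-1}u_{yy}\varphi,\qquad P^T\varphi=h^{-1}\psi,\qquad \psi_y=\varphi=0\quad\text{at }y=0.
\end{equation}
Let $\varphi(t)\in C_c^\infty(0,\infty)$ and $\psi(t)=ih^{-1}\int_y^\infty u_y\varphi(t)$, and solve backwards in time. By \eqref{TG},
\begin{equation}\label{dual}
\int\varphi(t)\,T_k(t,r)w_0\,dy=\int\varphi(r)\,w_0\,dy.
\end{equation}
The equations \eqref{adj} imply $P^T(\psi_y+ih^{-1}u_y\varphi)=0$. The bracket vanishes at time $t$ and at the wall, so
\begin{equation}\label{constraint}
\psi_y+ih^{-1}u_y\varphi=0 .
\end{equation}

\begin{lemma}\label{max}
For $0\le s\le r\le t$ we have $\|\psi(r)\|_0\le\max\{\|\psi(s)\|_0,\|\psi(t)\|_0\}$. If $U_s$ is monotone, then $\|\psi(r)\|_0\le\|\psi(t)\|_0$.
\end{lemma}

\begin{proof}
We use the backward time $\tau=t-r$, and extend $\rho=|\psi|^2$ and $u_y$ evenly in $y$. Note that $\rho\to0$ at infinity. By \eqref{adj} and \eqref{constraint},
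\begin{equation}\label{sub}
\mathcal D\rho:=\rho_\tau-\rho_{yy}+2\frac{u_{yy}}{u_y}\rho_y=-2|\psi_y|^2\qquad\text{where }u_y\ne0 .
\end{equation}
If $U_s$ is monotone and not zero, then $u_y$ has no zeros at positive times, and the second claim is the usual maximum principle. If $U_s\equiv0$, then $\psi=0$.

At a zero of $u_y$ we have $\psi_y=0$ and $\psi_{yy}=-ih^{-1}u_{yy}\varphi$. The sign of the diffusion is thus reversed there:
\begin{equation}\label{reverse}
\rho_y=0,\qquad\rho_\tau=-\rho_{yy}\qquad\text{where }u_y=0 .
\end{equation}

For the first claim we may assume that $u_y,u_{yy},u_{yyy}$ have no common zero at positive times. Indeed, let $u^1={\rm erf}\big(y/(2\sqrt{1+t})\big)$. By Sard's theorem for $u_y/u^1_y$, the flow $u+\ep u^1$ has this property for almost every $\ep$, and $\psi$ depends continuously on $\ep$.

Suppose that the claim fails. Let $\tau_0\in(0,t-s)$ be the last $\tau$ at which $\rho$ attains its space-time maximum, and let $(\tau_0,y_0)$ be a maximum point.

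Every maximum point is a zero of $u_y$. Otherwise the strong maximum principle makes $\rho$ constant on an open set. There $\psi_y=0$ by \eqref{sub}, then $\varphi=0$ by \eqref{constraint}, and $\psi=0$ by \eqref{adj}, which is absurd.

The zero $y_0$ is not double. If it were, $u_y$ would vanish only at $(\tau_0,y_0)$ in a small rectangle $[\tau_0-\eta,\tau_0]\times[y_0-\eta,y_0+\eta]$, because $\pd_\tau u_y=-u_{yyy}\neq0$. By the weak maximum principle, the parabolic boundary of this rectangle would contain a maximum point.

So $y_0$ lies on a curve $a(\tau)$ of simple zeros. Near it, set $q=|u-u(a)|$. The function $H=(\rho-\rho(a))/q$ is smooth. Since $\mathcal Du=0$, we have $\mathcal Dq=q_{yy}(a)>0$. By \eqref{sub} and \eqref{reverse}, $\mathcal D(qH)\le H(a)q_{yy}(a)$, that is,
\[
H_\tau\le H_{yy}+2\Big(\frac{q_y}q-\frac{u_{yy}}{u_y}\Big)H_y-\frac{q_{yy}(a)}q\big(H-H(a)\big).
\]
Consider the maximum of $H(\tau,\cdot)$ over a small interval around $y_0$. At an interior maximum point we have $H_\tau\le0$. This is clear away from $a$, and if the point is $a$ itself, the right side tends to $2H_{yy}(a)\le0$. At $\tau_0$ we have $H\le0$, with strict inequality at the ends of the interval. Hence $H\le0$ for $\tau$ slightly larger than $\tau_0$. Then $\rho_{yy}(a)\le0$, and $\rho(\tau,a(\tau))$ is non-decreasing by \eqref{reverse}. This contradicts the choice of $\tau_0$.
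\end{proof}

We use the lemma in the following form. If $\varphi(t)$ is bounded uniformly in $k$ and has fixed compact support, then for $s\le r\le t$
\begin{equation}\label{transfer}
\Big|\int\varphi(t)\,T_k(t,r)w_0\,dy\Big|\le e^{Ck^{1/4}}\big(1+\|T_k(t,s)\|\big)\|w_0\|_\alpha .
\end{equation}
Indeed, \eqref{adj}, Lemma \ref{max} and \eqref{constraint} give $\|\varphi(r)\|_0\le Ck(1+\|\varphi(s)\|_{L^1})$. The bound \eqref{crude} also holds for \eqref{adj}. With $\alpha'=k^{1/4}$, it shows that the region $y>C'k^{1/4}$ contributes at most $1$ to $\|\varphi(s)\|_{L^1}$ if $C'$ is large. By \eqref{dual}, the rest contributes at most $Ce^{\alpha C'k^{1/4}}\|T_k(t,s)\|$.

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm2}]
Apply Proposition \ref{asym} with $n=1$ and $\lambda=\Gamma$. By \eqref{TG} and \eqref{JQ}, uniformly for $\|w_0\|_\alpha\le1$,
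\[
T_k(t,s)w_0=k^{1/4}\beta(t)e^{\Theta(t)}\Big(i\sqrt{2\pi/\omega(t)}\;\ell_1(s)(0,w_0)\;u_y1_{y>a(t)}+o(1)\Big).
\]
The norm of the functional $w_0\mapsto\ell_1(s)(0,w_0)$ tends to $e^{-\alpha a(s)}(8|\omega(s)|\gamma(s))^{-1/2}$. Now use $|\omega|=\sqrt2\gamma$ and \eqref{beta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
(ii) Each $t_0\in[0,\delta]$ has a neighbourhood in $[0,\delta]$ on which \eqref{dom} holds with $\lambda\equiv\sigma$. The curves are those through the finitely many critical points with $\gamma(t_0,\cdot)=\sigma$. Finitely many applications of Proposition \ref{asym}, together with \eqref{TG}, give $\|T_k(t,s)\|\le C\sqrt k\,e^{\sigma\sqrt k(t-s)}$.

(i) and (iv). Let $t>0$ and $\Gamma(t)>0$. Near $t$, $\Gamma$ is the maximum of finitely many analytic functions $\gamma(\cdot,a_j(\cdot))$. For $r<t$ close to $t$, one of them, say the first, equals $\Gamma$ on $[r,t]$, and \eqref{dom} holds there with $\lambda=\Gamma$. Let $w_0$ be the indicator function of a small neighbourhood of $a_1(r)$. Choose $\varphi\in C_c^\infty(a_1(t),\infty)$ with $\int u_y(t)\varphi\ne0$. Proposition \ref{asym} and \eqref{JQ} give, for large $k$,
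\[
\Big|\int\varphi\,T_k(t,r)w_0\,dy\Big|\ge\ep k^{1/4}\exp\Big(\sqrt k\int_r^t\Gamma\Big).
\]
Taking $t\le\delta$ with $\Gamma(t)>\sigma$ proves (i). Taking $r>s$ and using \eqref{transfer} proves (iv).

(iii) If $U_s$ is monotone, then $u_y$ does not change sign, so $\Gamma\equiv0$. Moreover $\|\psi(r)\|_0\le h^{-1}\|U_s'\|_0\|\varphi(t)\|_{L^1}$ by Lemma \ref{max}. By Duhamel's formula, $\varphi(s)$ is the sum of a function with $L^1$ norm at most $\|\varphi(t)\|_{L^1}$ and a function bounded by $k(t-s)\|U_s'\|_0\|\varphi(t)\|_{L^1}$. The stated estimate follows from \eqref{dual}.

Conversely, suppose that $\Gamma=0$ on $[0,\delta]$. Then $u_{yy}$ vanishes wherever $u_y$ does. So $\pd_y|u_y|={\rm sgn}(u_y)u_{yy}$ is Lipschitz in $y$, and $|u_y|$ solves the heat equation on $(0,\delta)\times\R$. The two non-negative solutions $|u_y|\pm u_y$ have product zero, so one of them vanishes identically. Thus $U_s$ is monotone.
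\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By (iii), there are $t_n\downarrow0$ with $\Gamma(t_n)>0$. By (iv), there are $k_n\uparrow\infty$ and $w_n$ with $\|w_n\|_\alpha=1$ and $\|T_{k_n}(t_n,0)w_n\|_0\ge\exp(2\sqrt{k_n}/\log k_n)$. The datum
\[
\Re\sum_n\exp\big(-\sqrt{k_n}/\log k_n\big)e^{ik_nx}w_n(y)
\]
has the required regularity, and the Fourier coefficients of a solution cannot be polynomially bounded in $k$ on any interval $(0,\delta)$.
\end{proof}

\section{Growth on arbitrary time intervals}\label{sec3}

A mode attached to a critical point of level $c$ oscillates in time with frequency $kc$. To prove Theorem \ref{thm3}, we follow the size of a solution as a function of time, frequency and position.

\subsection{Localization in time and frequency}

All cut-off functions are now taken in the Gevrey class $3/2$. Such a function $\chi(t)=\int\hat\chi(\tau)e^{i\tau t}d\tau$ satisfies $|\hat\chi(\tau)|\le Ce^{-\ep|\tau|^{2/3}}$. If it is supported in $t>0$, so do $\chi u(\cdot,y)$ and $\chi u_{yy}(\cdot,y)$, uniformly in $y$.

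A family $Z=Z_h(t,y)$, indexed by a sequence $h\to0$, is \emph{tempered} if $e^{\alpha y}|\pd_t^jZ|\le e^{C/h}$ for $j\le2$, locally in $t$. By \eqref{crude} and parabolic regularity, $G(t,s)f_h$ is tempered for $t>s$ if $\|f_h\|_\alpha$ is bounded. After cutting off $Z$ away from the times considered, define
\begin{gather*}
\tilde Z(t,c,y)=\int_\R Z(t+hr,y)\,e^{icr/h-r^2/2}\,dr,\\
F_Z(X)=\limsup_{h\to0,\ X'\to X}h\log\big(e^{\alpha y'}|\tilde Z(X')|\big).
\end{gather*}
Here $X=(t,c,y)$ ranges over $(0,\infty)\times[-\infty,\infty]\times[0,\infty]$, and boundaries of sets are taken relative to this space. The function $F_Z$ is upper semicontinuous, locally bounded above, and independent of the cut-off. We have
\begin{equation}\label{conv}
\widetilde{\chi Z}(t,c,y)=\int\hat\chi(\tau)e^{i\tau t}\tilde Z(t,c+h^2\tau,y)\,d\tau .
\end{equation}
We shall use three properties.
\begin{itemize}
\item[(F1)] $F_{\chi Z}\le F_Z$.
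\item[(F2)] Suppose that $e^{ik\int c(t)dt}Z$ is holomorphic in $t$ near a real interval and bounded there by $e^{(g+o(1))/h}$, with $c(t)$ real analytic and $g(t,y)$ continuous. Then $F_Z\le g$ where $c=c(t)$, and $F_Z=-\infty$ elsewhere.
\item[(F3)] If $F_Z=-\infty$ at $c=\pm\infty$, and $Y$ is tempered with fixed compact support, then
\begin{align*}
\limsup_{h\to0,\ t'\to t}h\log\|Z(t')\|_\alpha&\le\max F_Z(t,\cdot,\cdot),\\
\limsup_{h\to0}h\log\Big|\iint Z\cdot Y\Big|&\le\max\big(F_Z(t,c,y)+F_Y(t,-c,y)\big).
\end{align*}
\end{itemize}
The first follows from \eqref{conv}, and the second from a small shift of the contour near the centre of the Gaussian. The third follows from the inversion and Plancherel formulas. Large $|c|$ do not contribute to these, since there $e^{\alpha y}|\tilde Z|\le\min(e^{-K/h},c^{-2}e^{C/h})$ with $K$ arbitrarily large.

In the next two lemmas $Z$ and $LZ$ are tempered, and $Z$ satisfies the boundary conditions in \eqref{sys} if the region considered meets the wall.

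\begin{lemma}\label{blow}
Let $N$ be compact, and let $\phi=\phi_1(t,c)+\phi_2(y)$ be continuous, with $\phi_1$ Lipschitz and $\phi_2'\in C_c(0,\infty)$. Assume that $2\phi_2'^2<|u-c|$ at the points of $N$ with $y\in{\rm supp}\,\phi_2'$, and that
\begin{equation}\label{interior}
\max_N(F_Z-\phi)>\max\Big\{\max_{\pd N}(F_Z-\phi),\ \max_N(F_{LZ}-\phi)\Big\}.
\end{equation}
Then $F_Z-\phi$ has a maximum point with $y_0\in\cC(t_0)$ and $c_0=u(t_0,y_0)$. If $\phi$ is a $C^1$ function of $t$ alone, then also $\phi'(t_0)\le\gamma(t_0,y_0)$.
\end{lemma}

\begin{proof}
Choose $X_h=(t_h,c_h,y_h)\in N$ at which $e^{\alpha y-\phi/h}|\tilde Z|$ is at least half its supremum over $N$. Along a subsequence, $h$ times the logarithm of this supremum tends to $\max_N(F_Z-\phi)$, and $X_h$ tends to a maximum point $(t_0,c_0,y_0)$, which is interior. Put
\[
Y(\theta,\kappa,y)=e^{ic_h\theta/h}\,\frac{\tilde Z(t_h+h\theta,c_h+h\kappa,y)}{|\tilde Z(X_h)|},\qquad
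e_h(y)=e^{(\phi_2(y)-\phi_2(y_h))/h}.
\]
For bounded $\theta$ and $y$ near $y_h$ we have $|Y|\le Ce^{C\min(|\kappa|,1/h)}e_h$. The definition of $\tilde Z$ gives
\begin{equation}\label{CR}
(\pd_\theta+i\pd_\kappa+i\kappa)Y=0,
\end{equation}
so $e^{\kappa^2/2}Y$ is holomorphic in $\theta+i\kappa$. By Cauchy's estimates, derivatives of order $j$ in $(\theta,\kappa)$ obey the same bound with a factor $(1+|\kappa|)^j$.

Apply \eqref{conv} to the coefficients of $L$, and expand $Y(\theta,\kappa+h\tau,y)$ in $h\tau$. The remainders are integrable, because $\min(h|\tau|,1/h)\le|\tau|^{1/2}$. The contribution of $LZ$ is exponentially small by \eqref{interior}. For bounded $(\theta,\kappa)$ we obtain
\begin{equation}\label{Yeq}
Y_\theta+u_tY_\kappa+ih^{-1}(u-c_h)Y-hY_{yy}-B(u_{yy})Y=O(he_h),
\end{equation}
with coefficients evaluated at $(t_h+h\theta,y)$.

Let $\varrho$ be the largest number in $(0,h^{1/2}]$ for which
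\[
q_h(z)=\varrho^2h^{-2}\big(u(t_h,y_h+\varrho z)-c_h\big)
\]
is bounded by $1$ on $[-1,1]$. Since $q_h'''\to0$, a subsequence of $q_h$ converges to a real polynomial $q$ of degree at most two. We use the variable $z=(y-y_h)/\varrho$.

Suppose first that $\varrho/h^{1/2}\to0$. Then $q\not\equiv0$, and by \eqref{Yeq}, $Y(0,0,\cdot)$ converges to a solution of $f''=iqf$ with $|f(0)|=1$. If $e_h\to1$ locally in $z$, then $f$ is bounded, on the line or on a half-line with the boundary conditions of \eqref{sys}. The identity $(|f|^2)''=2|f'|^2$ forces $f'=0$, and hence $qf=0$, which is impossible. Otherwise $y_0\in{\rm supp}\,\phi_2'$, $c_0$ is finite, $\varrho\sim h|u(t_0,y_0)-c_0|^{-1/2}$ and $q=\pm1$. Then $|f|\le2e^{\lambda z}$ on $\R$ with $|\lambda|<1/\sqrt2$. This is again impossible, as $\Re\sqrt{\pm i}=1/\sqrt2$.

So $\varrho\ge\ep h^{1/2}$ along a subsequence, and $q_h$ remains locally bounded if we replace $\varrho$ by $h^{1/2}$. In particular,
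\begin{equation}\label{near}
u(t_h,y_h)-c_h=O(h),\qquad u_y(t_h,y_h)=O(h^{1/2}),
\end{equation}
which proves the first claim. With $b=u_{yy}(t_0,y_0)=q''$, a subsequence of $Y$ converges to a solution of
\begin{equation}\label{limit}
Y_\theta+bY_\kappa+i(b\theta+q(z))Y-Y_{zz}=B(b)Y,\qquad |Y(0,0,0)|=1 .
\end{equation}
If $b\ne0$, then on each line $\kappa-b\theta={\rm const}$ this is \eqref{model}, up to a translation in $z$ and a phase. If $\phi=\phi(t)$ is $C^1$, then $|Y|\le2e^{\phi'(t_0)\theta}$. We evolve from time $-\theta$ to $0$, using \eqref{mehler} if $b\ne0$ and heat kernel domination if $b=0$. This gives $1\le C(1+\theta)e^{(\gamma(t_0,y_0)-\phi'(t_0))\theta}$ for all large $\theta$, which proves the second claim.
\end{proof}

We write $d$ for $d_{t,c}$ when the time and the level are clear. By Fatou's lemma, $d$ is lower semicontinuous in all its arguments.

\begin{lemma}\label{agmon}
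Fix $t$, $c\in\R$ and a closed interval $D\subset[0,\infty]$. Let $D_0$ consist of the critical points of level $c$ in $D$ and of the end points of $D$ other than $0,\infty$. Then for $y\in D$, $F_Z(t,c,y)$ is at most the larger of
\[
\max_{y'\in D_0}\big(F_Z(t,c,y')-d(y',y)\big)\quad\text{and}\quad\max_{y'\in D}\big(F_{LZ}(t,c,y')-d(y',y)\big).
\]
For solutions of \eqref{sys}, $F_Z=-\infty$ at $c=\pm\infty$.
\end{lemma}

\begin{proof}
Suppose that the inequality fails at $\bar y$. Define $\phi_2$ by $\phi_2(\bar y)=0$ and
\[
\phi_2'=\chi\,{\rm sgn}(y-\bar y)\sqrt{|u(t,y)-c|/2},
\]
where $0\le\chi<1$ is compactly supported in $\{0<y<\infty,\ y\ne\bar y,\ u\ne c\}$. As $\chi$ increases to $1$, $\phi_2$ increases to $d(\cdot,\bar y)$. By upper semicontinuity and compactness, for a suitable $\chi$ the inequality still fails with $\phi_2$ in place of $d(\cdot,\bar y)$.

Let $N$ be the product of a small neighbourhood of $(t,c)$ with $D$, and let $\phi_1(t',c')=K(|t'-t|+|\arctan c'-\arctan c|)$. For large $K$, \eqref{interior} holds, and $F_Z-\phi<F_Z(t,c,\bar y)$ at all points $(t',u(t',y'),y')\in N$ with $y'\in\cC(t')$. This contradicts Lemma \ref{blow}. For $c=\pm\infty$, argue in the same way with $\phi_2=0$.
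\end{proof}

\subsection{The upper bound}

We recall two classical facts about a non-zero bounded solution of the heat equation on the line. Its number of sign changes does not increase with time \cite{Ka}. At a zero of order $n\ge2$, exactly $n$ simple zeros merge and at most one emerges \cite{An}. We apply them to $u_y$, under the assumption of Theorem \ref{thm3}. It follows that $\cC(r)$ is finite for $r>0$, and that outside finitely many \emph{exceptional} times the zeros of $u_y$ are simple and their number is locally constant. Between exceptional times, $\cC(r)$ thus consists of finitely many disjoint continuous \emph{branches}, one of which is $\infty$. The branches have limits at positive exceptional times, because $\cC$ is finite there.

\begin{prop}\label{upper}
Let $Z=G(\cdot,s)f_h$ with $\|f_h\|_\alpha$ bounded, and let $r>s$. Then
\[
F_Z(r,c,y)\le\sup_a\big\{\cA(a)-d_{r,c}(a(r-),y)\big\},
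\]
where $a$ runs over the itineraries on $(s,r)$ with final level $c$.
\end{prop}

\begin{proof}
For $y\in\cC(r)$ put $V(r,y)=F_Z(r,u(r,y),y)$. By Lemma \ref{agmon}, it suffices to bound $V$ at points where it is finite. We construct an itinerary backwards in time.

\emph{Between exceptional times.} Let $a_j$ be a branch over an interval $[r_0,r_1]\subset(s,\infty)$ without exceptional times, and let $\gamma_j=\gamma(\cdot,a_j)$. We claim that either
\[
V(r_1,a_j(r_1))\le V(r_0,a_j(r_0))+\int_{r_0}^{r_1}\gamma_j,
\]
or there are $r'\in[r_0,r_1]$ and a critical point $y'\ne a_j(r')$, of the same level as $a_j(r')$, with
\[
V(r_1,a_j(r_1))\le V(r',y')-d(y',a_j(r'))+\int_{r'}^{r_1}\gamma_j .
\]

Let $N$ be the tube of radius $\eta$ around the curve $(r,u(r,a_j),a_j)$, $r_0\le r\le r_1+\eta$, with distances in $y$ measured by $\arctan y$. Let $\phi'=\gamma_j+\eta$ up to time $r_1$. After $r_1$, let $\phi'>\gamma_j$ be so large that $F_Z-\phi$ is not maximal at time $r_1+\eta$. By Lemma \ref{blow}, the maximum is attained on $\pd N$. So it is attained at the initial point of the curve, or at a point $(r',c',y'')$ off the curve. In the second case, Lemma \ref{agmon} gives a critical point $y'$ of level $c'$ with $F_Z(r',c',y'')\le V(r',y')-d(y',y'')$. Maximality excludes $y'=a_j(r')$. The claim follows by semicontinuity as $\eta\to0$.

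On $[r_0,r_1]$ the cost of a jump is bounded below by a positive number, and $V$ is bounded above. So finitely many applications of the claim lead back to time $r_0$. Now let $r_0$ decrease to the preceding exceptional time, or to $s$, and prolong the path along its first branch. The loss is arbitrarily small. In the first case this is by upper semicontinuity, and in the second because $V(r_0,\cdot)\le C(r_0-s)$ by \eqref{crude}.

\emph{At an exceptional time $r_*$.} Given $y\in\cC(r_*)$, consider the critical points $y'$ of the same level with $V(r_*,y')-d(y',y)\ge V(r_*,y)$. We jump to one of them, $y_*$, with the largest value $V_*=V(r_*,y_*)$. By the triangle inequality, $V(r_*,y')-d(y',y_*)<V_*$ for every other critical point $y'$ of this level. Lemma \ref{agmon} then shows that $F_Z(r_*,\cdot,\cdot)$ has a strict local maximum at $(u(r_*,y_*),y_*)$.

Take a small rectangle around this point. On its boundary, $F_Z\le V_*-\ep$ for $|r-r_*|\le\eta$, if $\eta$ is small. Apply Lemma \ref{blow} on the resulting box, with $\phi'=C>\sup\gamma$ before $r_*$ and $\phi'$ large afterwards. We find a point of the rectangle where $F_Z(r_*-\eta,\cdot,\cdot)\ge V_*-C\eta$. By Lemma \ref{agmon}, we may take it to be a critical point with its level. For small $\eta$ it lies on a branch ending at $y_*$. We follow this branch, again with an arbitrarily small loss.

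Alternating the two steps, we reach time $s$. Simultaneous jumps are merged by the triangle inequality.
\end{proof}

Proposition \ref{upper}, (F3) and \eqref{TG} give the upper bound in Theorem \ref{thm3}.

\subsection{Approximate solutions with exponentially small error}

We keep the notation of Section \ref{approx}, but $Q$ now denotes a more accurate solution. An error is \emph{relatively small} if it is $O(e^{-\ep/h})$ times the exponential factor of the function concerned. Note that $\Re S=d(a(t),y)$ at real points near the curve.

\begin{lemma}\label{quasi}
Let $a$ be a curve of non-degenerate critical points on a compact interval $I\subset(0,\infty)$.

{\rm(a)} In a complex neighbourhood of the curve there are holomorphic functions
\[
Q=e^{\Theta-S/h}\zeta,\qquad Q^*=(\psi,\varphi)=e^{-\Theta-S/h}\zeta^*
\]
such that $LQ$, $L^TQ^*$ and $\psi_y+ih^{-1}u_y\varphi$ are relatively small. The amplitudes have expansions in powers of $h$. That of $\zeta$ solves \eqref{transport}, and that of $\zeta^*$ begins with a non-vanishing multiple of $(2p_y,1)$.

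{\rm(b)} Let $t_*\in I$ and $y_1\in(0,\infty)$, with $u(t_*,y_1)\ne c(t_*)$. Suppose that no critical point of level $c(t_*)$ lies strictly between $a(t_*)$ and $y_1$. For $t$ near $t_*$, $Q$ extends from a smaller neighbourhood of the curve to a tempered family on an open interval containing $a(t_*)$ and $y_1$. Near $a(t_*)$ it has the same form and $LQ$ is relatively small, and elsewhere $LQ=0$. Near $y_1$ it has the form $e^{\Theta-S/h}\zeta$, holomorphic in $t$, with $\Re S(t_*,y)=d(a(t_*),y)$. Here $S$ and the expansion of $\zeta$ are continued along a complex path on which $p\ne0$.
\end{lemma}

\begin{proof}
(a) For $\zeta=\sum_j\zeta^{(j)}(t)x^j$ put
\[
|\zeta|_\rho=\sum_j\rho^j\sup_{{\rm dist}(t,I)<\rho}|\zeta^{(j)}(t)|,\qquad [\zeta]_\rho=|\zeta|_\rho+|x\pd_x\zeta|_\rho .
\]
We take $\rho\in[\rho_0,2\rho_0]$ with $\rho_0$ small. The operator $\cT$ differs from $2\omega(x\pd_x+1)-B(b)$ by an operator of norm $O(\rho)$ from $[\cdot]_\rho$ to $|\cdot|_\rho$, whose values vanish at $x=0$. A Neumann series therefore inverts $\cT$ on the functions with $(2\omega,1)\cdot\zeta^{(0)}=0$, and $[\cT^{-1}g]_\rho\le C|g|_\rho$.

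We solve \eqref{transport} with $\zeta_n=\zeta_n^\perp+\beta_n(t)\zeta_0$, where $\zeta_n^\perp$ is given by this inverse and $\beta_n$ vanishes at a fixed time. Condition \eqref{solv} determines $\dot\beta_n$. It is bounded by $C[\zeta_n^\perp]_\rho$, because the time derivative in \eqref{solv} can be moved onto $(2\omega,1)$. Cauchy's estimates now give
\[
[\zeta_{n+1}]_{\rho'}\le C\big|(\pd_t-\pd_y^2)\zeta_n\big|_{\rho'}\le\frac C{\rho-\rho'}[\zeta_n]_\rho .
\]
With $n$ equal steps in $\rho$ we obtain $[\zeta_n]_{\rho_0}\le C(Cn)^n$. We truncate the series at $n=\lfloor(eCh)^{-1}\rfloor$. Only the last term contributes to $LQ$, and it is relatively small.

Exchanging the two components turns $B^T$ into $B$. So $Q^*$ is obtained in the same way, with $\pd_t$ and $S_t$ replaced by their negatives. The formal series for $\psi_y+ih^{-1}u_y\varphi$ is annihilated by $P^T$. Its first non-zero coefficient would lie in the kernel of $2p\pd_y+p_y+\omega+S_t$. This operator multiplies the lowest power $x^j$ by $2\omega(j+1)$, so it is injective. Thus the series vanishes, and again only the last term remains after truncation.

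(b) Say $y_1>a(t_*)$. The zeros of $u(t_*,\cdot)-c(t_*)$ in between are simple. Let $\bar y$ be one of them, with $u_y>0$ say. The branch of $p$ with $\Re p>0$ has argument $-\pi/4$ on the left of $\bar y$. Continued below $\bar y$, it has argument $\pi/4$ on the right. So $S-S(\bar y)$ maps a lower half-neighbourhood of $\bar y$ conformally onto a neighbourhood of the vertex in the sector $-5\pi/4\le\arg\le\pi/4$. We bypass $\bar y$ along the preimage of the broken line through $\eta(-1+i)$, $-i\eta$, $\eta(1+i)$. If $u_y<0$, we use the mirror image.

This gives a path $\mathcal P$, from a real point near $a(t_*)$ to a real point $y_2$ just beyond $y_1$, along which $p\neq0$ and $\Re S$ increases at a positive rate. Both properties persist for complex $t$ near $t_*$. On the real parts of $\mathcal P$ we have $\Re S(t_*,y)=d(a(t_*),y)$.

Write $\cT=2p\pd_y+\mathcal M$. We continue $\zeta_n$ along $\mathcal P$ by variation of constants, integrating the term $\pd_y^2\zeta_n$ once by parts. Each step of \eqref{transport} then costs one derivative. Cauchy's estimates on shrinking neighbourhoods of $\{t_*\}\times\mathcal P$ again give $|\zeta_n|\le C(Cn)^n$. After lowering the order of truncation, $LQ$ is relatively small near $\mathcal P$.

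Let $\check Q$ solve $L\check Q=0$ with the same Cauchy data as $Q$ at $y=y_2$. The vector $Y=e^{-\Theta}(\check Q,h\check Q_y)$ satisfies $hY_y=(A_0+h^2A_1\pd_t)Y$, with bounded holomorphic matrices $A_0,A_1$. On a smaller disc in $t$ and for bounded complex $y$, the $n$th term of its Picard series is at most $(C/h)^n(1+h^2n)^n/n!$ times the size of the data. For small $h$ the series converges, with sum at most $e^{C/h}$. So $\check Q$ exists and is tempered.

Along $\mathcal P$, the function $v=e^{-\Theta+S/h}(\check Q-Q)$ has zero Cauchy data at $y_2$ and satisfies $hv_{yy}-2pv_y=(\mathcal M+h\pd_t)v+g$, where $g=O(e^{-\ep/h})$. Hence
\[
v(y)=\int_y^{y_2}\Big(\frac1h\int_y^{y'}e^{2(S(y'')-S(y'))/h}dy''\Big)\big((\mathcal M+h\pd_t)v+g\big)(y')\,dy'.
\]
The kernel is bounded, because $\Re S$ increases along $\mathcal P$. On a smaller disc in $t$, the $n$th iterate of this operator has norm at most $C^n(1+hn)^n/n!$. So $v$ and $v_y$ are $O(e^{-\ep/h})$. Finally, we pass from $Q$ to $\check Q$ by a cut-off in $y$ on the initial real part of $\mathcal P$.
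\end{proof}

\subsection{The lower bound}

Let $a$ be a regular itinerary. For $s'>s$ close to $s$, every itinerary on $(s',t)$ extends back to $s$ along a branch, and this changes its action by $O(s'-s)$. So $a$ remains regular on $(s',t)$. Its action is positive, by comparison with the itinerary $\infty$. In view of \eqref{transfer}, we may replace $s$ by $s'$, provided we find $w_0$ and uniformly bounded smooth functions $\varphi_h$, with fixed compact support, such that
\begin{equation}\label{goal}
h\log\Big|\int\varphi_h\,T_k(t,s)w_0\,dy\Big|\to\cA(a).
\end{equation}

Let $s=t_0<t_1<\dots<t_n=t$, where $t_1,\dots,t_{n-1}$ are the jump times. On $(t_{j-1},t_j)$, $a$ coincides with a non-degenerate curve $a_j$, which now extends to a neighbourhood of the closed interval. Let $c_j$ be its level and $\gamma_j=\gamma(\cdot,a_j)$. Let $A(r)$ be the action of $a$ on $(s,r)$, and $A_j=A(t_j)$. We take for $w_0$ the indicator function of a small neighbourhood of $a_1(s)$, and put $Z=G(\cdot,s)(0,w_0)$.

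Let $r>s$ and $t_{j-1}-\eta\le r\le t_j$, with $\eta$ small. An itinerary on $(s,r)$ with final level $c_j(r)$ can be continued by jumping to $a_j(r)$, following $a_j$ until $t_j$, and then following $a$. Either the result is $a$, or (R3) applies. Proposition \ref{upper} therefore gives
\begin{multline}\label{star}
F_Z(r,c_j(r),y)\le\max\Big\{A(r)-d(a(r-),y),\\
A_j-\ep_0-\int_r^{t_j}\gamma_j+d(y,a_j(r))\Big\},
\end{multline}
where the first entry is absent for $r<t_{j-1}$. We shall prove by induction that, for $1\le j<n$,
\begin{equation}\label{Hj}
F_Z\big(t_j,c_j(t_j),a_j(t_j)\big)=A_j\quad\text{along every subsequence of }h.
\end{equation}
In Steps 1--3 we assume \eqref{Hj} for $j-1$. We write $t_*=t_{j-1}$, $c_*=c_j(t_*)$, $y_-=a_{j-1}(t_*)$, $y_+=a_j(t_*)$ and $X_*=(t_*,c_*,y_-)$. Say $y_-<y_+$; the other case is symmetric.

\smallskip
\emph{Step 1. The solution at a jump.} Fix $y_1<y_+$ close to $y_+$. Let $Q$ be given by Lemma \ref{quasi}(b) for $a_{j-1}$, with $\Theta(t_*)=0$ and $\beta(t_*)=1$. Then $\tilde Q_1(X_*)\to\int e^{\omega r-(1+ib)r^2/2}dr\ne0$. Put
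\[
\xi=\tilde Z_1(X_*)/\tilde Q_1(X_*),\qquad R=Z-\xi Q,
\]
so that $\limsup h\log|\xi|\le A_{j-1}$. We claim that $F_R(X_*)<A_{j-1}$.

Suppose not. Take a small rectangle around $(c_*,y_-)$, and let $N$ be its product with $[t_*-\eta,t_*+\eta]$. By \eqref{star}, Lemma \ref{agmon} and (F2), the following hold for small $\eta$, with $\ep$ independent of $\eta$. On the lateral boundary of $N$ we have $F_R\le A_{j-1}-\ep$. At time $t_*-\eta$ we have $F_R\le A(t_*-\eta)$. On all of $N$ we have $F_{LR}\le A_{j-1}-\ep$. So $R$ satisfies \eqref{interior} with
\[
\phi=\tfrac12\gamma(t_*,y_-)(t-t_*)\ \text{ for }t\le t_*,\qquad \phi=K(t-t_*)\ \text{ for }t\ge t_*,
\]
if $K$ is large.

The proof of Lemma \ref{blow} produces a non-zero solution $Y$ of \eqref{CR} and \eqref{limit}, with $b\neq0$, which is bounded for $\theta\le0$. By \eqref{mehler}, on each line $\kappa-b\theta={\rm const}$ it is a multiple of the growing mode, so its modulus is proportional to $e^{\gamma\theta}$. Neither slope of $\phi$ equals $\gamma$, so $(t_h-t_*)/h$ must be bounded. By \eqref{near}, we may then centre the rescaling at $X_*$, and we obtain
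\[
Y=\mu(\kappa-b\theta)\,e^{-ib\theta^2/2+\omega\theta-\omega z^2/2}(1,2\omega).
\]
Equation \eqref{CR} becomes $(i-b)\mu'(\kappa)+(\omega+i\kappa)\mu(\kappa)=0$, and $\mu(0)=0$ by the choice of $\xi$. Hence $Y=0$, a contradiction.

The claim and the induction hypothesis give $h\log|\xi|\to A_{j-1}$. Moreover $F_R(t_*,c_*,y_1)\le A_{j-1}-d(y_-,y_1)$, by \eqref{star} and (F2). Lemma \ref{agmon} on $[y_-,y_1]$ now yields
\begin{equation}\label{R}
F_R(t_*,c_*,y)<A_{j-1}-d(y_-,y),\qquad y_-\le y<y_1 .
\end{equation}

\smallskip
\emph{Step 2. Reduction to a flux.} Let $Q^*=(\psi,\varphi)$ be given by Lemma \ref{quasi}(a) for $a_j$. Denote its phase functions by $\Theta^*,S^*,p^*$, with $\Theta^*(t_j)=0$. Let $\chi(t,y)$ be a cut-off equal to $1$ near the curve $a_j$ and supported where $Q^*$ is defined. For $t$ near $t_*$ we take $\chi$ independent of $t$, and increasing from $0$ to $1$ on a short interval $D$ just to the left of $y_1$. Let $\chi_0(t)$ rise from $0$ to $1$ in $(t_*-\eta,t_*-\eta/2)$ and fall back to $0$ in $(t_j-\eta,t_j+\eta)$. With $\mathcal I(r)=\int Z\cdot\chi Q^*\,dy$, the equation $LZ=0$ gives
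\begin{equation}\label{green}
\int\chi_0'\,\mathcal I\,dr=\iint\chi_0\,Z\cdot L^T(\chi Q^*)\,dy\,dr .
\end{equation}

Call a quantity \emph{negligible} if it is $O(e^{(A_j-\ep)/h})$. By (F1)--(F3), pairings of $Z$ with $Q^*$ are controlled by
\[
F_Z(r,c_j(r),y)+\int_r^{t_j}\gamma_j-d(y,a_j(r)).
\]
By \eqref{star}, this is at most $A_j$ for $r\le t_j$. Equality is possible only if $r\ge t_*$ and $y=a_j(r)$, or if $r=t_*$ and $y\in[y_-,y_+]$. Times slightly larger than $t_j$ are handled by upper semicontinuity.

Thus, for small $\eta$, the part of \eqref{green} where $\chi_0$ rises is negligible. So is the term containing $L^TQ^*$, and so are the terms containing derivatives of $\chi$, except near $\{t_*\}\times D$. There \eqref{R} allows us to replace $Z$ by $\xi Q$. After an integration by parts, the right side of \eqref{green} equals, up to negligible terms,
\begin{equation}\label{flux}
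\xi\int_D\int\chi_1(r)\chi_y\,W\,dr\,dy,\qquad W=Q_y\cdot Q^*-Q\cdot Q^*_y .
\end{equation}
Here $\chi_1$ is a cut-off with small support, equal to $1$ near $t_*$.

\smallskip
\emph{Step 3. The flux does not vanish.} The leading coefficient of $W$ is zero at $r=t_*$, so we first rewrite $W$. Set
\[
g=\pd_yQ_2-\frac{u_{yy}}{u_y}Q_2+ih^{-1}u_yQ_1,\qquad g^*=-\frac{ih\psi}{u_y}.
\]
In terms of $w$, $g$ is the quantity $w_y-(u_{yy}/u_y)w$ of \cite{AWXY,MW}. Up to relatively small errors,
\begin{equation}\label{g}
Pg=2\Big(\frac{u_{yy}}{u_y}\Big)_yg,\qquad W=g_yg^*-gg_y^*-\pd_t(Q_2g^*).
\end{equation}
The first identity follows from $LQ=0$ and the heat equation. For the second, use also the relations
\[
g_y^*=-\varphi-\frac{u_{yy}}{u_y}g^*,\qquad g_t^*=\Big(iku-\frac{u_{yyy}}{u_y}\Big)g^*+\varphi_y-\frac{u_{yy}}{u_y}\varphi,
\]
which follow from \eqref{adj} and \eqref{constraint}.

The coefficient of $h^{-1}$ in the expansion of $g$ vanishes, because $2pp_y=iu_y$. Hence $g=e^{\Theta-S/h}(g_0+O(h))$. The function $g_0$ has a pole on $a_{j-1}$ with residue $-2\omega\beta\ne0$. By \eqref{g}, it solves $2p\pd_yg_0+(p_y+\omega-S_t)g_0=0$. As $p\ne0$ along the path of continuation, $g_0\ne0$ on $D$. Also $g^*=he^{-\Theta^*-S^*/h}(g_0^*+O(h))$ with $g_0^*\ne0$. Therefore
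\[
g_yg^*-gg_y^*=e^{\Theta-\Theta^*-(S+S^*)/h}\big((p^*-p)g_0g_0^*+O(h)\big).
\]
At $r=t_*$ we have $p^*=-p\ne0$ on $D$. So $S+S^*$ is constant there, with real part $d(y_-,y_+)$.

The phase $-k\int(c_{j-1}-c_j)$ is stationary at $t_*$. Since $\dot c=u_{yy}$ along a critical curve, its second derivative is $-kb_0$ with $b_0=u_{yy}(t_*,y_-)-u_{yy}(t_*,y_+)$, and $b_0\ne0$ by (R2). A cut-off of Gevrey class $3/2$ has an extension with $\bar\pd\chi_1=O(\exp(-\ep|\Im r|^{-2}))$, see \cite{Dy}. We may therefore move the contour in $r$ into the valleys of this phase, with an error $O(\exp(-\ep h^{-4/3}))$. The last term in \eqref{g} gives an integral against $\chi_1'$, which has no stationary point and is of the same size. For the remaining terms we put $r=t_*+h\theta$. By dominated convergence, uniformly on $D$,
\[
\int\chi_1W\,dr=h\,e^{-\Theta^*(t_*)-(S+S^*)(t_*)/h}\big(C_*(y)+o(1)\big).
\]
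Here $C_*(y)$ is $-2pg_0g_0^*$ times a Fresnel integral $\int e^{-ib_0\theta^2/2+b_1(y)\theta}d\theta$, so it is continuous and non-zero. If $D$ is short enough, $\int_D\chi_yC_*\ne0$. Thus the modulus of \eqref{flux} is $e^{(A_j+o(1))/h}$, because
\[
A_{j-1}-d(y_-,y_+)+\int_{t_*}^{t_j}\gamma_j=A_j .
\]

\smallskip
\emph{Step 4. Conclusion.} Let $j<n$. If \eqref{Hj} failed along a subsequence, then for small $\eta$ the part of \eqref{green} where $\chi_0$ falls would be negligible along it. This contradicts Steps 2 and 3.

For $j=1$ we argue in the same way, with $\chi_0=1$ near $s$. The place of \eqref{flux} is taken by the boundary term $\mathcal I(s)$, whose modulus is comparable to $h^{1/2}e^{A_1/h}$. The times close to $s$ contribute negligibly to the right side of \eqref{green}, by \eqref{crude} and the bound
\[
|L^T(\chi Q^*)|\le C\exp\Big(h^{-1}\Big(\int_r^{t_j}\gamma_j-\ep\Big)\Big).
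\]
This starts the induction.

For $j=n$ we take $\chi_0=1$ near $t$, which produces the boundary term $\mathcal I(t)$. The times close to $t$ contribute negligibly, by the same bound, Proposition \ref{upper} and (F3). Hence $h\log|\mathcal I(t)|\to A_n=\cA(a)$. Finally, at time $t$,
\[
\mathcal I(t)=\int\chi\varphi\,JZ\,dy-\int\Big(\int_0^yZ_1\Big)\big((\chi\psi)_y+ih^{-1}u_y\chi\varphi\big)\,dy,
\]
and the last integral is negligible by Lemma \ref{quasi}(a). This proves \eqref{goal} with $\varphi_h=\chi\varphi(t)$, and completes the proof of Theorem \ref{thm3}. \qed

\section{Further discussions}\label{sec4}

We first show that the optimal itinerary can jump. For small $\ep\ge0$, define a shear flow by
\[
u_y(1,y)=\big((y^2-1)^3+\ep\big)e^{-y^2/4},\qquad u(t,0)=0 .
\]
This is a combination of even derivatives of the heat kernel, so the flow exists for all $t>0$; we take $t=\frac12$ as the initial time. At each time $u_y$ is a Gaussian times an even polynomial of degree six, so it has at most three positive zeros. Also $u(1,1)<0<U_0$.

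Put $t=1-\varrho^2/6$, $y=1+\varrho z$ and $\ep=2\nu\varrho^3$. Expansion in heat polynomials shows that $\frac12e^{1/4}\varrho^{-4}(u(t,y)-u(t,1))$ is an analytic function of $(z,\varrho,\nu)$, equal to
\[
z^4-2z^2+\nu z+\tfrac45\varrho\big(z^5-\tfrac{10}3z^3+\tfrac53z\big)+O(\varrho^2+\nu\varrho).
\]
For small $\varrho$ and $\nu$ there are two minima $a_\pm$ near $z=\pm1$, separated by a maximum. Their levels satisfy
\begin{equation}\label{levels}
c_+-c_-=2e^{-1/4}\varrho^4\big(2\nu-\tfrac{16}{15}\varrho+O(\nu^2+\varrho^2)\big).
\end{equation}
Fix $s<1$ close to $1$. When $\ep=0$, \eqref{levels} gives $\dot c_+>\dot c_-$, and so $\gamma(\cdot,a_+)>\gamma(\cdot,a_-)$ on $(s,1)$.

Now let $\ep>0$ be small. While $\nu$ is small, the bracket in \eqref{levels} increases with $t$. It vanishes once, transversally, at a value of $\varrho$ comparable to $\ep^{1/4}$. When $\nu$ is no longer small, $\varrho=O(\ep^{1/3})$, and the quartic $z^4-2z^2+\nu z$ describes the critical points. Its right minimum stays above its left one until it merges with the maximum. After that only $a_-$ remains.

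There are thus exactly three itineraries on $(s,1)$: the constant $\infty$, the curve $a_-$, and the one that follows $a_+$ and then jumps to $a_-$. As $\ep\to0$, the jump time tends to $1$ and the cost of the jump tends to $0$. So the third itinerary is regular for small $\ep$, and Theorem \ref{thm3} gives
\[
\int_s^1\gamma(r,a_-(r))\,dr<\lim_{k\to\infty}\frac{\log\|T_k(1,s)\|}{\sqrt k}<\int_s^1\Gamma(r)\,dr .
\]

Next, consider the three-dimensional equations linearized around a shear flow $(u_s,v_s,0)(t,z)$, as in \cite{LWY,LY}. Let $\mathbf e\in\mathbb Z^2\setminus\{0\}$. For a perturbation with tangential frequency $k\mathbf e$, the scalar product of $\mathbf e$ with the tangential velocity solves \eqref{mode} around $\mathbf e\cdot(u_s,v_s)$. Our lower bounds and Corollary \ref{cor} therefore carry over as soon as some $\mathbf e\cdot(U_s,V_s)$ is not monotone. Such an $\mathbf e$ exists unless $(U_s,V_s)$ is a fixed vector times a monotone function, since two non-zero vectors that do not point in the same direction are separated by a rational line through the origin.

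Finally, we leave open whether the bound in Theorem \ref{thm3} is attained when no itinerary is regular. Two optimal itineraries may then interfere, or the optimal one may pass through a degenerate critical point, a tangential crossing of levels, or $y=\infty$.

\end{document}
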